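# Finite-time blowup and energy escape for smooth swirl-free Euler flows: a sharp threshold at dimension eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 11$ we construct smooth, finite-energy, swirl-free solutions of the unforced incompressible Euler equations in $\mathbb R^d$, with compactly supported vorticity, that blow up in finite time. The velocity becomes unbounded at an explicit rate, and after rescaling it converges to Hill's spherical vortex. All but an arbitrarily small fraction of the energy reaches spatial infinity at the blowup time. In the same class of data, all solutions are global when $4\le d\le 10$. The proof uses no computer assistance.

## 1. Introduction

### 1.1 The result

Consider the Euler equations
$$\partial_tu+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0$$
in $\mathbb R^d=\mathbb R^{m+1}\times\mathbb R^2$, where $m=d-3\ge1$. Write $x=(x',x'')$, $r=|x'|$ and $s=|x''|$. A flow equivariant under $O(m+1)\times O(2)$ has the form $u=u_r(r,s)e_r+u_s(r,s)e_s$. Such flows are called *bi-rotational without swirl*. Define $\omega$ and $\xi$ by
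$$\omega=\partial_ru_s-\partial_su_r=5r^ms\,\xi .$$
The Euler equations then reduce to $\partial_t\xi+u\cdot\nabla\xi=0$.

Let $\mathcal C_d$ be the class of such divergence-free fields that decay at infinity and satisfy $0\le\xi\in C_c^\infty(\mathbb R^d\setminus\{r=0\})$. These fields belong to every $H^k(\mathbb R^d)$. Each generates a unique local smooth solution, which stays in $\mathcal C_d$, conserves energy, and continues as long as $\omega$ remains bounded [2, 22].

Let $v_*$ be *Hill's vortex*: the decaying divergence-free field on $\mathbb R^3$ with $\operatorname{curl}v_*=5\cdot\mathbf 1_{|y|<1}\,e_1\times y$.

**Theorem.**

**(a)** *If $4\le d\le10$, every solution with datum in $\mathcal C_d$ is global and smooth.*

**(b)** *Let $d\ge11$ and $\vartheta>0$. There is $u_0\in\mathcal C_d$ whose solution has a finite lifespan $T$. Moreover, there are functions $R(t),a(t)$ and constants $C_1,C_2,M>0$ such that the following hold as $t\uparrow T$.*

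1. $R\sim C_1(T-t)^{-7/(d-10)}$ *and* $a\sim C_2(T-t)^{3(d-3)/(d-10)}$.
2. *With $U=R^{d-3}a^2$, locally uniformly in $(y_1,\rho)\in\mathbb R\times[0,\infty)$,*
$$U^{-1}(u_r,u_s)(t,R+ay_1,a\rho)\to(v_{*,1},v_{*,\rho})(y_1,\rho).$$
3. $\|u(t)\|_\infty\asymp(T-t)^{-(d-3)/(d-10)}$ *and* $\|\omega(t)\|_\infty\gtrsim(T-t)^{-4(d-3)/(d-10)}$.
4. $\displaystyle\liminf_{t\uparrow T}\int_{(r-R)^2+s^2\le M^2a^2}|u|^2dx\ge(1-\vartheta)\|u_0\|_2^2$.

By item 4, at most a fraction $\vartheta$ of the energy remains in any bounded set as $t\uparrow T$.

Part (b) holds for *every* datum satisfying the explicit condition (5.1), provided the parameter $\varepsilon_0$ there is small. That condition imposes no bound on derivatives. It persists when $\xi_0$ is composed with any equivariant diffeomorphism uniformly close to the identity.

### 1.2 Previous results and what is new

*Swirl-free blowup from non-smooth data.* Elgindi [18] proved blowup for axisymmetric swirl-free $C^{1,\alpha}$ flows in $\mathbb R^3$ with small $\alpha$. Córdoba, Martínez-Zoroa and Zheng [13] confined the non-smoothness to one point. Chen [4], the starting point of this paper, did the same for asymptotically self-similar singularities. The full range $\alpha<1/3$ was reached by Shkoller [31], Chen [5], Shao–Wei–Zhang–Zhang [30] and Bang–Cheskidov [3]. The paper [30] treats all $d\ge3$ and $\alpha<1-2/d$, with data smooth away from the origin.

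*Blowup from smooth data.* Chen and Hou [6] gave a computer-assisted proof of nearly self-similar blowup, with swirl, at a solid boundary. Without boundary, unforced blowup was obtained in 2026 by OpenAI on $\mathbb R^3$ ([26]; see [32]), by Alpöge–Buckmaster–Coiculescu on $\mathbb T^3$ with bounded velocity [1], and by Shao–Wei–Zhang for axisymmetric flows with swirl [29]. These three proofs select the datum through an infinite cascade of corrections. See [19] for a computational approach to self-similar profiles in $\mathbb R^3$.

*High dimensions.* Drivas–Elgindi [15] and Miller–Tsai [24] raised the possibility that smooth swirl-free flows blow up when $d$ is large. For bi-rotational flows, global regularity is known in $\mathbb R^4$ under decay assumptions [11], and there are growth estimates [16, 21]. For the axisymmetric class with $d\le 6$, see [23].

To my knowledge, the Theorem gives the first blowup from smooth swirl-free data. Among smooth, unforced, finite-energy Euler flows on a whole Euclidean space, it also appears to be the first rigorous example with an identified blowup profile and rate, with unbounded velocity, or with loss of energy at the first singular time. Part (a) shows that the dimension is optimal in $\mathcal C_d$.

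The result has three limitations. The singularity forms at spatial infinity. The symmetry group is $O(d-2)\times O(2)$, so the question in [15], posed for $O(d-1)$, is not settled here. Finally, $\xi_0$ must be constant on the vortex core, so I do not claim stability under arbitrary smooth perturbations.

### 1.3 The mechanism

Place a Hill vortex of radius $a$ in each normal space of the sphere $\{r=R,\ s=0\}$. It travels outward with speed comparable to $R^ma^2$, and its energy is comparable to $R^{3m}a^7$. Conservation of energy forces $a\asymp R^{-3m/7}$. Hence $R'\asymp R^{m/7}$, which blows up exactly when $m>7$.

The volume $R^ma^3$ of the core tends to zero, so the vortex must shed fluid continuously. This idea of erosion is due to Childress [7] and Childress–Gilbert–Valiant [8], for colliding rings in $\mathbb R^3$. Global eroding solutions of that kind were recently constructed in [12] from the Sadovskii dipole.

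The main tool here is a Lyapunov functional for Hill's vortex that loses coercivity at the rear stagnation point, where fluid leaves. Its dissipation is computed in Legendre polynomials, which Moffatt and Moore [25] used to study the linearized problem. The weight plays the role of the exponential weights of Pego and Weinstein [27]. The orbital stability of Hill's vortex [9] and its filamentation [10] are known but are not used.

Implicit constants depend only on $d$ unless stated otherwise.

## 2. General estimates and proof of (a)

Put $p=(r,x'')\in(0,\infty)\times\mathbb R^2$, so that $dx=|S^m|r^mdp$ on invariant functions. Put $\zeta=r^m\xi$, so that $\omega=5s\zeta$. For two points $p,\bar p$ set
$$D=|(r-\bar r,s-\bar s)|,\qquad D_+=|(r-\bar r,s+\bar s)|,\qquad \Theta=\min(1,\bar r/D)^m .$$
Then $\bar s\le D_+\asymp D+s$. On axisymmetric functions, $d\bar p=2\pi\bar s\,d\bar r\,d\bar s$.

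**Lemma 1.** *We have $u(p)=\int k(p,\bar p)\zeta(\bar p)\,d\bar p$, where $k=(k_r,k_s)$ depends on $(r,s,\bar r,\bar s)$ and*
$$|\nabla_{r,s}^jk|\lesssim\frac{\Theta\,\bar s^2}{D^{1+j}D_+^2}\quad(j=0,1),\qquad |k_s|\lesssim\frac{\Theta\, s\bar s^2}{DD_+^3}.\tag{2.1}$$

*Proof.* The Biot–Savart law is
$$u(x)=\frac1{|S^{d-1}|}\int\omega(\bar x)\,\frac{((x-\bar x)\cdot\bar e_r)\bar e_s-((x-\bar x)\cdot\bar e_s)\bar e_r}{|x-\bar x|^d}\,d\bar x .$$
Integrate first over the sphere $|\bar x'|=\bar r$. Its points are at distance at least $|p-\bar p|$ from $x$, and those within distance $l$ have measure $O(\min(l,\bar r)^m)$. A dyadic sum gives
$$u=\int\omega(\bar p)\,\mathcal M(r,\bar r,x''-\bar x'')\,\bar e_s\,d\bar p,\qquad |\nabla_p^j\mathcal M|\lesssim\Theta\,|p-\bar p|^{-2-j}.$$
Thus $k$ is $5\bar s$ times the average of $\mathcal M\bar e_s$ over the circle $|\bar x''|=\bar s$. The average of $|p-\bar p|^{-2}$ over this circle is $1/(DD_+)$. Hence $|\nabla^jk|\lesssim\Theta\bar s/(D^{1+j}D_+)$.

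This proves the first bound if $\bar s\ge D_+/8$. Otherwise $D\asymp D_+$. Since $\bar e_s$ has mean zero, we may subtract the value of $\mathcal M$ at $\bar x''=0$, which gains a factor $\bar s/D_+$.

The bound for $k_s$ follows from the case $j=0$ if $s\ge D/2$. If $s<D/2$, it follows from the case $j=1$ and $k_s|_{s=0}=0$. ∎

**Lemma 2.** *If $\zeta\ge0$ and $I=\int\zeta^{9/4}s^2dp$, then*
$$|u|\lesssim I^{4/9}s^{-2/9},\qquad |u|\lesssim\|\zeta\|_\infty^{1/10}I^{2/5}.$$

*Proof.* By (2.1) and Hölder's inequality, the region $D>l$ contributes at most
$$CI^{4/9}\Big(\int_l^\infty D^{-4/5}(D+s)^{-3/5}dD\Big)^{5/9}\lesssim I^{4/9}(s+l)^{-2/9}.$$
Taking $l=0$ gives the first bound. If $s\le l$, the region $D<l$ contributes $O(\|\zeta\|_\infty l^2)$. Using the first bound when $s>l$, we get $|u|\lesssim\|\zeta\|_\infty l^2+I^{4/9}l^{-2/9}$ for every $l>0$. Optimize in $l$. ∎

**Lemma 3.** *Let $\sigma=1$ or $2\le\sigma<m$, and let $Z_\sigma=\int r^{m+\sigma}s^2\xi\,dx$. If $\operatorname{supp}\xi(t)\subset\{|x|\le S\}$, then $|Z_\sigma'(t)|\lesssim S^{\sigma-1}\|u_0\|_2^2$.*

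*Proof.* The field $X=2r^\sigma e_r-(m+\sigma)r^{\sigma-1}s\,e_s$ is divergence free, and $|\nabla X|\lesssim|x|^{\sigma-1}$. The transport equation gives
$$5Z_\sigma'=\int\omega\,(u_sX_r-u_rX_s)\,dx=\int X\cdot\big(\tfrac12\nabla|u|^2-u\cdot\nabla u\big)dx=\int u\otimes u:\nabla X\,dx .$$
The boundary terms vanish because $u=O(|x|^{1-d})$. This settles $\sigma=1$.

Outside the ball of radius $S$ the field $u$ is harmonic. The mean value property and the maximum principle give $|u|\lesssim S^{-d/2}\|u\|_2(S/|x|)^{d-2}$ for $|x|\ge2S$. For $\sigma<m$ this yields $\int|x|^{\sigma-1}|u|^2\lesssim S^{\sigma-1}\|u\|_2^2$. ∎

**Proof of (a).** Here constants may depend on $u_0$. Let $m\le7$ and $S(t)=1+\max_{\operatorname{supp}\xi(t)}|x|$. Lemma 3 gives $Z_1\lesssim1+t$. The norms $\|\xi\|_1$ and $\|\xi\|_\infty$ are conserved, so $I\lesssim\int r^{5m/4}s^2\xi\,dx$.

If $4\le m\le7$, then $I\lesssim S^{m/4-1}Z_1$. If $m\le3$, Hölder's inequality gives $I\lesssim Z_1^\theta S^{2-2\theta}$ with $\theta=\frac{5m}{4(m+1)}\in[\frac58,1)$. In both cases $I\lesssim(1+t)S^{3/4}$. By Lemma 2,
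$$S'\le\|u\|_\infty\lesssim S^{m/10+3/10}(1+t)^{2/5}\le(1+t)^{2/5}S .$$
So $S$, and with it $\|\omega\|_\infty\lesssim S^{m+1}$, is bounded on bounded time intervals. ∎

From now on $m\ge8$.

## 3. Rescaling around Hill's vortex

Given positive $C^1$ functions $R(t)$ and $a(t)$, set
$$y=\frac{(r-R,\,x'')}a\in\mathbb R^3,\qquad u=R^ma^2v,\qquad \frac{d\tau}{dt}=R^ma,\qquad \varepsilon=\frac aR,\qquad W=(1+\varepsilon y_1)^m .$$
Then $\operatorname{div}(Wv)=0$, $\operatorname{curl}v=5W\xi\,e_1\times y$, and
$$\partial_\tau\xi+V\cdot\nabla\xi=0,\qquad V=v-ce_1+by,\qquad c=\frac{R_\tau}a,\quad b=-\frac{a_\tau}a.\tag{3.1}$$
The linear map $\xi\mapsto v=v[\xi]$ is that of Lemma 1, with $(r,s,\zeta)$ replaced by $(y_1+1/\varepsilon,\rho,W\xi)$. We use the notation
$$\rho=|(y_2,y_3)|,\qquad \lambda=|y|,\qquad \hat y=y/\lambda,\qquad \mu=y_1/\lambda,\qquad h=\sqrt{1+\mu},$$
$$\delta=\varepsilon^{1/3},\qquad L=\varepsilon^{-5/12},\qquad \ell=\log(1/\varepsilon).$$
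Thus $h$ measures the angular distance to the rear pole $\mu=-1$. Barred letters refer to the source point $\bar y$. If $\lambda,\bar\lambda\in[\frac12,2]$, then $\rho\lesssim h$ and $D\gtrsim|h-\bar h|$.

For axisymmetric $\zeta$ on $\mathbb R^3$, define $\mathcal A[\zeta]=(-\Delta)^{-1}(5\zeta\,e_1\times y)$ and
$$B[\zeta]=\operatorname{curl}\mathcal A[\zeta]=\frac5{4\pi}\int\frac{(e_1\times\bar y)\times(y-\bar y)}{|y-\bar y|^3}\zeta(\bar y)\,d\bar y=\int k_0(y,\bar y)\zeta(\bar y)\,d\bar y.\tag{3.2}$$
Here $k_0$ is the average of the displayed kernel over rotations of $\bar y$ about the axis. It is homogeneous of degree $-1$. By the proof of Lemma 1, it satisfies (2.1) with $\Theta=1$.

**Lemma 4.** *Let $0\le\xi\le1$ be supported in $\lambda\le4$. On each fixed ball, as $\varepsilon\to0$,*
$$v[\xi]=B[\xi]+\varepsilon B'[\xi]+O(\varepsilon^2\ell),\qquad B'[\xi]=\frac m2\big(3B[y_1\xi]-y_1B[\xi]+e_1\times\mathcal A[\xi]\big).$$
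*Moreover $\int W|v[\xi]|^2dy=\int|B[\xi]|^2dy+O(\varepsilon)$.*

*Proof.* The Newtonian potential in $\mathbb R^d$ of the rescaled vorticity two-form has the form $A\,e_r\wedge e_s$. The function $A$ vanishes on $\{r=0\}\cup\{s=0\}$ and decays like $|x|^{2-d}$. With $e_\phi=e_1\times y/\rho$, we have $v=W^{-1}\operatorname{curl}(WAe_\phi)$. The function $\tilde A=W^{1/2}A$ solves
$$\Big(-\Delta_y+\frac1{\rho^2}+\frac{m(m+2)\varepsilon^2}{4(1+\varepsilon y_1)^2}\Big)\tilde A=5W^{3/2}\rho\,\xi .$$

Write $\mathcal A[W^{3/2}\xi]=A^\sharp e_\phi$. Its source has mean zero, so $|A^\sharp|\lesssim(1+\lambda)^{-2}$. The maximum principle gives $0\le\tilde A\le A^\sharp$.

On the ball $\lambda<1/(2\varepsilon)$, the field $(A^\sharp-\tilde A)e_\phi$ therefore has Laplacian $O(\varepsilon^2(1+\lambda)^{-2})$ and boundary values $O(\varepsilon^2)$. Hence it is $O(\varepsilon^2\ell)$ in $C^1$ on fixed balls. Now expand $W$ in the identities
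$$v=W^{-1}\operatorname{curl}(W^{1/2}\tilde Ae_\phi),\qquad \int W|v|^2=5\int W^{3/2}\tilde A\rho\,\xi .\qquad∎$$

Let $\xi_*=\mathbf 1_{\lambda<1}$, so that $v_*=B[\xi_*]$. The field $V_*=v_*-\frac23e_1$ has Stokes stream function $-(1-\mu^2)n(\lambda)$, where [20]
$$n=\tfrac12\lambda^2(\lambda^2-1)\quad(\lambda\le1),\qquad n=\tfrac13(\lambda^2-\lambda^{-1})\quad(\lambda\ge1).$$
The function $n$ is $C^{1,1}$, with $n(1)=0$, $n'(1)=1$, and $n'>0$ for $\lambda\ge\frac34$. With $J=n'/\lambda^2$,
$$V_*\cdot\nabla n=-2\mu Jn,\qquad V_*\cdot\nabla\mu=-(1-\mu^2)J.\tag{3.3}$$
We use (3.3) only for $\lambda>\frac34$. From now on we redefine $n$ to be the negative constant $n(\frac34)$ for $\lambda\le\frac34$.

If a potential equals $g(\mu)\,e_1\times y$ on the unit sphere, the normal component of its curl there is $-((1-\mu^2)g)'$. For $\mathcal A[\xi_*]$ and $\mathcal A[y_1\xi_*]$ we have $g=\frac13$ and $g=\frac\mu7$, respectively. So on the unit sphere
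$$\hat y\cdot B'[\xi_*]=\frac m2\Big(\frac{3(3\mu^2-1)}7-\frac{2\mu^2}3-\frac{1-\mu^2}3\Big)=\frac m{21}(10\mu^2-8).\tag{3.4}$$

## 4. The linearized motion of the boundary

For a function $q(\mu)$, define $Kq$ by requiring that $\mathcal A[q\,d\sigma]=(Kq)\,e_1\times y$ on $S^2$, where $d\sigma$ is surface measure. The normal velocity induced on $S^2$ by this sheet is
$$Nq=-\big((1-\mu^2)Kq\big)' .$$
Let $P_j$ be the Legendre polynomials. The components of $P_j'(\mu)\,e_1\times y$ are spherical harmonics of degree $j$. Hence
$$KP_j'=\frac5{2j+1}P_j',\qquad NP_j'=\frac{5j(j+1)}{2j+1}P_j.\tag{4.1}$$
Equivalently, for smooth $q$,
$$Nq(\hat y)=-\frac5{4\pi}\int_{S^2}\frac{((1-\bar\mu^2)q)'}{|\hat y-\sigma|}\,d\sigma.\tag{4.2}$$
Set
$$\|q\|^2=\int_{-1}^1h^4q^2\,d\mu,\qquad Q(q)=\int_{-1}^1h^4q\,Nq\,d\mu,\qquad \alpha_i(q)=\int_{-1}^1h^4\mu^iq\,d\mu .$$

**Lemma 5.** *The form $Q$ extends from polynomials to a bounded quadratic form for $\|\cdot\|$. If $\alpha_0(q)=\alpha_1(q)=0$, then $Q(q)\le\frac9{10}\|q\|^2$. Consequently there is an absolute constant $\Lambda$ such that, for all $q$,*
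$$Q(q)-\Lambda\big(\alpha_0(q)^2+\alpha_1(q)^2\big)\le\tfrac{19}{20}\|q\|^2.\tag{4.3}$$

*Proof.* Let $q$ be a polynomial. Put $x_j=\frac12\int(1+\mu)qP_j\,d\mu$ and $X^2=\sum(2j+1)x_j^2$, so that $\|q\|^2=2X^2$. By (4.1), $Nq=5\sum a_jP_j$ with $a_j=\frac12\int(1-\mu^2)qP_j'\,d\mu$.

The identity $(1-\mu)(P_j'+P_{j+1}')=(j+1)(P_j-P_{j+1})$ gives
$$a_0=0,\qquad a_j+a_{j+1}=(j+1)(x_j-x_{j+1}).\tag{4.4}$$
Thus $a_j=-jx_j+s_j$, where $s_j=\sum_{i<j}(-1)^{j-1-i}(2i+1)x_i$. By Cauchy–Schwarz, $|s_j|\le jX$.

The three-term recurrence for $\mu P_j$ gives
$$\frac Q{10}=\sum_{j\ge0}x_j\Big(a_j+\frac j{2j-1}a_{j-1}+\frac{j+1}{2j+3}a_{j+1}\Big).$$
Eliminate $a_{j\pm1}$ using (4.4), and then substitute for $a_j$. With $d_j=(2j-1)(2j+3)$, the result is
$$\frac Q{10}=\sum_{j\ge0}\Big(\frac{x_j^2}{2j+3}+\frac{2(j+1)^2}{(2j+1)(2j+3)}x_jx_{j+1}-\frac{2s_jx_j}{d_j}\Big).\tag{4.5}$$
Since $(2j+1)/d_j^2=\frac18\big((2j-1)^{-2}-(2j+3)^{-2}\big)$, we have
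$$\sum_{j\ge3}\frac{2|s_jx_j|}{d_j}\le X^2\Big(\sum_{j\ge3}\frac{2j+1}{d_j^2}\Big)^{1/2}=X^2\sqrt{\tfrac18\big(\tfrac1{25}+\tfrac1{49}\big)}\le0.09\,X^2.\tag{4.6}$$
In particular $Q$ is bounded.

The conditions $\alpha_0=\alpha_1=0$ say that $x_1=-x_0$ and $x_2=x_0$. Then $s_1=x_0$, $s_2=-4x_0$, and $X^2=9x_0^2+\sum_{j\ge3}(2j+1)x_j^2$. The terms of (4.5) involving only $x_0,x_1,x_2$ add up to
$$\big(\tfrac13+\tfrac15+\tfrac17-\tfrac23-\tfrac8{15}+\tfrac25+\tfrac8{21}\big)x_0^2=\tfrac9{35}x_0^2 .$$
For $j\ge2$ the coefficient of $x_jx_{j+1}$ is at most $\frac{18}{35}$. So the terms of (4.5) not covered by (4.6) total at most
$$\tfrac{18}{35}x_0^2+\big(\tfrac19+\tfrac{18}{35}\big)\sum_{j\ge3}x_j^2\le0.09\,X^2 .$$
Therefore $Q\le1.8X^2=0.9\|q\|^2$. This extends by density to all $q$ with $\alpha_0=\alpha_1=0$.

For (4.3), split $q$ into its projection on $\operatorname{span}\{1,\mu\}$ and the orthogonal part, and apply Young's inequality. ∎

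The next lemma gives the first correction to the shape of the vortex.

**Lemma 6.** *Let $\gamma=\frac{4m}{63}$, $b_1=\frac{2m}7$ and $c_1=\frac{4m}{21}$. There is $\eta\in C^\infty((-1,1])$ such that*
$$\big((1-\mu^2)\eta\big)'+N\eta+\frac m{21}(10\mu^2-8)+b_1-c_1\mu=0,\tag{4.7}$$
$$\Big|\partial_\mu^j\Big(\eta-\frac\gamma{1+\mu}\Big)\Big|\lesssim h^{-1-2j}\qquad(j=0,1,2).\tag{4.8}$$

*Proof.* Let
$$G_t(\mu)=(1+2\mu t+t^2)^{-3/2}=\sum_{j\ge1}(-t)^{j-1}P_j'(\mu),\qquad \pi(t)=\frac{25}{12t^2}-\frac14+\frac t6 .$$
Define
$$\eta=\gamma\int_0^1\pi(t)\,\big(G_t-1+3\mu t\big)\,dt .$$
The bracket is $O(t^2)$ as $t\to0$, together with its $\mu$-derivatives. We also have
$$\int_0^1(1+t)G_t\,dt=\frac1{1+\mu}.$$
For $t\ge\frac12$ we have $\pi(t)-(1+t)=O(1-t)$ and $|\partial_\mu^jG_t|\lesssim((1-t)^2+h^2)^{-3/2-j}$. These facts give (4.8).

The coefficients of $P_1'$ and $P_2'$ in $\eta$ vanish. For $j\ge3$, the coefficient of $P_j'$ is
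$$\gamma(-1)^{j-1}\int_0^1\pi(t)t^{j-1}dt=\gamma(-1)^{j-1}\frac{(2j+1)^2}{2(j-2)j(j+1)} .$$
Integration by parts shows that the coefficient of $P_j'$ in $1/(1+\mu)$ is $(-1)^{j-1}\frac{2j+1}{j(j+1)}$. The field $\eta\,e_1\times y$ lies in $L^1(S^2)$, and such fields are determined by their spherical harmonic coefficients. So (4.1) gives
$$\eta-K\eta=\gamma\Big(\frac1{1+\mu}-\frac32+\frac52\mu\Big).$$
Hence $((1-\mu^2)\eta)'+N\eta=\gamma(\frac32+3\mu-\frac{15}2\mu^2)$, which is (4.7). ∎

The sign $\gamma>0$ is essential. It means that vortical fluid leaves through the rear pole and no irrotational fluid is drawn in.

## 5. Data, modulation and bootstrap

Define
$$z=n(\lambda)-\varepsilon\eta(\mu),\qquad \nu=\varepsilon^{21/20},\qquad \beta(\mu)=\frac{2^{1/4}-(1+\mu)^{1/4}}{1-\mu^2}.$$
Then $\beta\asymp h^{-2}$, $|\beta'|\lesssim h^{-4}$, and $((1-\mu^2)\beta)'=-\frac14h^{-3/2}$. For small $\varepsilon$, the functions $z$ and $z\pm\nu\beta$ are negative for $\lambda\le\frac34$ and tend to $-\infty$ as $\mu\to-1$. We assign them the value $-\infty$ on the closed ray $\mu=-1$.

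**The data.** Let $\varepsilon_0$ be small, and set $R(0)=1$ and $a(0)=\varepsilon_0$. Take any smooth axisymmetric function $\xi_0(y)$ such that
$$0\le\xi_0\le1,\qquad \xi_0=1\ \text{ near }\{\lambda\le3,\ z\le-\varepsilon_0^2\},\qquad \operatorname{supp}\xi_0\subset\{\lambda<4,\ z<\varepsilon_0^2\}.\tag{5.1}$$
The first set is compact and lies in the second, which is open. So such data exist, and they belong to $\mathcal C_d$. Below, $o(1)$ denotes a quantity that tends to zero with $\varepsilon_0$, uniformly in time and in the datum.

**The Lyapunov functional.** Set
$$\tilde\xi=(\xi-\mathbf 1_{z<0})\mathbf 1_{\lambda<2},\qquad f=h^4z,\qquad F=\frac1{2\pi}\int\tilde\xi f\,dy,\qquad q(\mu)=\mathbf 1_{h>\delta}\int_0^2\tilde\xi\,\lambda^2d\lambda .$$
Since $0\le\xi\le1$, we have $\tilde\xi f\ge0$.

**Modulation.** Let $\xi^{\rm old}=\xi\mathbf 1_{y_1<-L}$, and write $v[\xi^{\rm old}](0)=c_{\rm old}\,e_1$. We determine $R$ and $a$ by prescribing in (3.1)
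$$b=b_1\varepsilon+\tilde b,\qquad c=\tfrac23+c_1\varepsilon+c_{\rm old}+\tilde c,\qquad \tilde b=-\Lambda\alpha_0(q),\quad \tilde c=\Lambda\alpha_1(q).\tag{5.2}$$
Given the Euler solution, this is a system of ordinary differential equations for $(R,a)$ whose right side is continuous in $(t,R,a)$. Fix a maximal solution, which exists by Peano's theorem.

**Bootstrap hypotheses.**

- **(H1)** In $\{\lambda\le2\}$, we have $z<\nu\beta$ on $\operatorname{supp}\xi$ and $z>-\nu\beta$ on $\operatorname{supp}(1-\xi)$.
- **(H2)** $\operatorname{supp}\xi\cap\{\lambda\ge2\}\subset\{y_1<0,\ \rho<1/L\}\cup\{y_1<-L\}$.
- **(H3)** $\operatorname{supp}\xi\subset\{|x|<2R\}$.
- **(H4)** $F<\varepsilon^{13/4}$ and $|c-\frac23|<\varepsilon^{1/2}$.

These conditions are open in time. They hold at $\tau=0$, because $F(0)\lesssim\varepsilon_0^4$ and $\rho\lesssim\varepsilon_0^{1/2}$ on $\operatorname{supp}\xi_0\cap\{\lambda\ge2\}$.

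**Proposition 7.** *If $\varepsilon_0$ is small enough, (H1)–(H4) never fail.*

Suppose they first fail at a time $\tau_*$. In Sections 6–8 we work on $[0,\tau_*]$, where their non-strict versions hold, with (H1) read in $\lambda<2$. We show that they hold strictly at $\tau_*$.

Define the layer and the tube by
$$\mathcal L=\{\lambda\le2:\ z-\nu\beta\le0\le z+\nu\beta\},\qquad \mathcal T=\{\lambda\ge2,\ -L\le y_1\le0,\ \rho\le1/L\}.$$
Then $\tilde\xi$ is supported in $\mathcal L$. By (4.8), and because $\gamma>0$,
$$h\gtrsim\varepsilon^{1/2},\qquad -C\varepsilon\le\lambda-1\le C\varepsilon/h^2,\qquad J\asymp1\qquad\text{on }\mathcal L.\tag{5.3}$$
In particular $J=1+O(\delta)$ on $\mathcal L\cap\{h>\delta\}$.

Let $\mathfrak m(\mu)=\int|\tilde\xi|\lambda^2d\lambda$, and let $F_1$ be the part of $F$ coming from $h>\delta$. At fixed $\mu$ we have $\lambda^2d\lambda=dz/J$. Also $\int_0^\infty gz\,dz\ge\frac12(\int_0^\infty g\,dz)^2$ whenever $0\le g\le1$. Apply this on each side of $z=0$, where $\tilde\xi$ has opposite signs. We obtain
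$$\|\mathfrak m\|^2\lesssim F,\qquad \|q\|^2\le(2+o(1))F_1.\tag{5.4}$$

## 6. The velocity field

### 6.1 Parameters, energy and impulse

By (5.4), $|\tilde b|+|\tilde c|\lesssim\varepsilon^{13/8}$. Therefore
$$-\varepsilon_\tau=\varepsilon(b+c\varepsilon)\asymp\varepsilon^2,\qquad \partial_\tau\log(R^{3m}a^7)=3mc\varepsilon-7b=O(\varepsilon^{3/2}).\tag{6.1}$$
It follows that
$$R^{3m}a^7=(1+o(1))\varepsilon_0^7,\qquad R_t=cR^ma^2\asymp\varepsilon_0^2R^{m/7}.$$

The conserved energy is $\|u\|_2^2=|S^m|R^{3m}a^7\int W|v|^2dy$. Evaluating it at $\tau=0$ with Lemma 4, we get at all times
$$\int W|v|^2dy=\int|v_*|^2dy+o(1).\tag{6.2}$$

Apply Lemma 3 with $\sigma=m/4$ and $S=2R$. Since $\sigma>m/7$,
$$Z_\sigma\lesssim\varepsilon_0^5+\varepsilon_0^5\int_1^R\bar R^{\,\sigma-1-m/7}d\bar R\lesssim\varepsilon_0^5R^{\sigma-m/7}\asymp R^{2m+\sigma}a^5 .$$
By (H3), $W\lesssim1$ on $\operatorname{supp}\xi$. Rescaling the last bound and using Lemma 2 gives
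$$\int W^{9/4}\xi\rho^2dy\lesssim1,\qquad |v|\lesssim(1+\rho)^{-2/9}.\tag{6.3}$$

### 6.2 Contributions of the different regions

By (H2) we can write
$$\xi=\xi_*+\xi'+\xi\mathbf 1_{\mathcal T}+\xi^{\rm old},\qquad \xi'=(\xi-\xi_*)\mathbf 1_{\lambda<2}.$$

*The old tail.* We claim that
$$|c_{\rm old}|\lesssim L^{-3},\qquad v[\xi^{\rm old}]=c_{\rm old}e_1+O(L^{-4})\ \text{ on fixed balls},\qquad |v_\rho[\xi^{\rm old}]|\lesssim\frac{\rho}{(1+L+y_1)^4}\ \text{ on }\mathcal T.\tag{6.4}$$
Sources with $\bar r\ge R/2$ satisfy $\int W\xi\bar\rho^2d\bar y\lesssim1$ by (6.3), and $D\ge L+y_1$. Those with $D\le1$ contribute at most $C\rho\iint_{D\le1}D^{-1}d\bar y_1d\bar\rho\lesssim\rho$ to $v_\rho$. So (2.1) gives (6.4) for these sources.

For sources with $\bar r\le R/2$ we have $D\gtrsim1/\varepsilon$ and $\Theta\lesssim W(\bar y)$. Splitting at $W=\varepsilon^4$, and using (6.3) and (H3), we find
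$$\int W^2\xi\bar\rho^2d\bar y\lesssim\varepsilon^{-1}+\varepsilon^8\varepsilon^{-5}.$$
These sources therefore generate velocity $O(\varepsilon^2)$ and gradient $O(\varepsilon^3)$. This proves (6.4).

*The tube.* Consider a bounded source supported in a cylinder $\bar\rho\le\varpi$. Splitting the integral at $D=\varpi$ in (2.1) shows that its velocity satisfies
$$|v|\lesssim\varpi^2,\qquad |v_\rho|\lesssim\varpi\rho.\tag{6.5}$$
For $v^{\mathcal T}=v[\xi\mathbf 1_{\mathcal T}]$, (6.5) and (2.1) give
$$|v^{\mathcal T}|\lesssim L^{-2},\quad |v_\rho^{\mathcal T}|\lesssim\rho/L\quad\text{everywhere},\qquad |v^{\mathcal T}|\lesssim L^{-4}=\varepsilon^{5/3}\quad\text{for }\lambda\le\tfrac32.\tag{6.6}$$

*The layer.* Let $\zeta$ be bounded and supported in $\{\frac12\le\lambda\le2,\ |\lambda-1|\lesssim\varepsilon/h^2\}$. This applies to $\xi'$ and $\tilde\xi$. For every $h_1>0$,
$$\int_{\bar h\le h_1}\bar\rho^2|\zeta|\,d\bar y\lesssim\varepsilon h_1^2.\tag{6.7}$$
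We claim that
$$|B[\zeta]|\lesssim\delta^2\ell,\quad |B_\rho[\zeta]|\lesssim\rho\,\delta\ell\quad\text{everywhere},\qquad |B[\zeta]|\lesssim\frac{\varepsilon\ell}{h+\delta}\quad\text{on }\mathcal L.\tag{6.8}$$
The part $\bar h\le\delta$ is covered by (6.5) with $\varpi\asymp\delta$. A dyadic part $\bar h\asymp h_1\ge\delta$ has its meridian section in a strip of thickness $O(\varepsilon/h_1^2)$. Over this strip, $\iint D^{-1}d\bar y_1d\bar\rho\lesssim\varepsilon\ell/h_1^2$. So this part contributes $O(\varepsilon\ell/h_1)$ to $B$ and $O(\rho\varepsilon\ell/h_1^2)$ to $B_\rho$. Summing gives the first two bounds.

If $h\ge2\delta$, sum only over $h_1\ge h/2$. The sources with $\bar h\le h/2$ have $D\gtrsim h$, and by (6.7) they contribute $O(\varepsilon/h)$. This proves (6.8).

*The total.* We also have $|\mathcal A[\xi']|\lesssim\|\xi'\|_1^{2/3}\lesssim(\varepsilon\ell)^{2/3}$, so $\varepsilon B'[\xi']=O(\varepsilon^{5/3}\ell)$ on fixed balls. Apply Lemma 4 to $\xi\mathbf 1_{\lambda<2}$. On fixed balls,
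$$w:=V-V_*=B[\xi']+\varepsilon B'[\xi_*]-(c_1\varepsilon+\tilde c)e_1+by+v^{\mathcal T}+O(\varepsilon^{5/3}\ell),\tag{6.9}$$
and in particular
$$v=v_*+O(\varepsilon^{2/3}\ell).\tag{6.10}$$
On $\mathcal L$ we have $|w\cdot\nabla\mu|\lesssim h^2|w|+h|w_\rho|$ and $h\gtrsim\varepsilon^{1/2}$. Therefore
$$|w|\lesssim\frac{\varepsilon\ell}{h+\delta},\qquad |w\cdot\nabla\mu|\lesssim\frac{\varepsilon\ell\,h^2}{(h+\delta)^2}\le\delta\ell h^2\qquad\text{on }\mathcal L.\tag{6.11}$$
By (6.8), the field
$$\tilde v=B[\tilde\xi\mathbf 1_{h>\delta}]$$
also satisfies (6.11).

### 6.3 The tail falls behind

We claim that $v=v_*+o(1)$ uniformly on the slab $-L\le y_1\le0$.

For $\rho\ge\rho_0$ with $\rho_0$ large, both fields are small by (6.3). Near points of the slab with $\rho\le\rho_0$, the quantities $v$, $\operatorname{div}v$ and $\operatorname{curl}v$ are bounded in terms of $\rho_0$. So $v$ is uniformly Hölder continuous there, and $W\asymp1$.

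For each fixed $M$, (6.2) and (6.10) give
$$\int_{\lambda>M}W|v|^2\le CM^{-3}+o(1).$$
Taking $M$ large therefore makes $v$ uniformly small on the part of the slab where $\rho\le\rho_0$ and $\lambda\ge M+1$. On $\lambda\le M+1$ we use (6.10). This proves the claim.

On the axis outside the unit ball, $V_{*,1}=-\frac23(1-\lambda^{-3})$. Also $bL$ and $L_\tau$ are $O(\varepsilon L)=o(1)$. Hence
$$V_1\le-\tfrac12\ \text{ and }\ V_1+L_\tau\le-\tfrac12\quad\text{on }\mathcal T\cup\{y_1=-L\},\qquad V\cdot y>0\quad\text{on }\mathcal T\cap\{\lambda=2\}.\tag{6.12}$$

## 7. The Lyapunov estimate

A dot denotes $\partial_\tau+V\cdot\nabla$.

**Lemma 8.** *On $\mathcal L$,*
$$\dot z=-2\mu Jz+\mathbf 1_{h>\delta}\big(\tilde v\cdot\nabla z+\tilde b-\tilde c\mu\big)+\mathcal R,\qquad |\mathcal R|\lesssim\frac{\varepsilon^{5/3}\ell}{h^2(h+\delta)}.\tag{7.1}$$

*Proof.* By (3.3) and (6.1),
$$\dot z=-2\mu Jz+\varepsilon J\big((1-\mu^2)\eta\big)'+w\cdot\nabla z+O(\varepsilon^2/h^2),\tag{7.2}$$
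where $w\cdot\nabla z=n'\,w\cdot\hat y-\varepsilon\eta'\,w\cdot\nabla\mu$. By (4.8), $|((1-\mu^2)\eta)'|\lesssim1/h$.

If $h\le4\delta$, then (6.11) shows that every term on the right of (7.2) after the first is $O(\varepsilon\delta\ell/h^2)$. The same is true of $\tilde v\cdot\nabla z$, $\tilde b$ and $\tilde c$. This proves (7.1) for $h\le4\delta$.

Now let $h>4\delta$. Put $\kappa=\varepsilon/h^2$, and write $\equiv$ for equality up to $O(\varepsilon^{5/3}\ell/h^3)$. In particular $\kappa^2\ell\equiv0$.

We have $\lambda,n',J=1+O(\kappa)$. So (6.11) gives $w\cdot\nabla z\equiv w\cdot\hat y$ and $\tilde v\cdot\nabla z\equiv\tilde v\cdot\hat y$. By (6.7), $B[\tilde\xi\mathbf 1_{\bar h\le\delta}]\equiv0$. The field $B'[\xi_*]$ is log-Lipschitz, so $\varepsilon B'[\xi_*](y)\equiv\varepsilon B'[\xi_*](\hat y)$. In view of (6.9), (6.6), (3.4) and (4.7), it remains to prove
$$\hat y\cdot B[\zeta](y)\equiv\varepsilon N\eta(\mu),\qquad \zeta=(\mathbf 1_{z<0}-\xi_*)\mathbf 1_{\lambda<2}.\tag{7.3}$$

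For $\bar h\ge\delta$, the surface $z=0$ is a graph $\bar\lambda=\Gamma(\bar\mu)$. With $\bar\kappa=\varepsilon/\bar h^2$, it satisfies
$$\Gamma=1+\varepsilon\eta+O(\bar\kappa^2),\qquad \Gamma'=\varepsilon\eta'(1+O(\bar\kappa)).$$
Choose a smooth cutoff $\chi(\bar\mu)$ that equals $1$ for $\frac23h\le\bar h\le\frac32h$, is supported in $\frac12h\le\bar h\le2h$, and satisfies $|\chi'|\lesssim h^{-2}$.

*Near part.* For axisymmetric $g$, a direct computation gives
$$-\Delta(y\cdot B[g])=y\cdot\operatorname{curl}(5g\,e_1\times y)=-5\lambda\,\partial_\mu\big((1-\mu^2)g\big).$$
With $\chi_1=(1-\bar\mu^2)\chi$, it follows that
$$y\cdot B[\chi\zeta](y)=-\frac5{4\pi}\int_{S^2}\Big(\chi_1'\int_1^\Gamma\frac{\bar\lambda^3d\bar\lambda}{|y-\bar\lambda\sigma|}+\frac{\chi_1\Gamma'\,\Gamma^3}{|y-\Gamma\sigma|}\Big)d\sigma .$$
Both $\chi_1'(\Gamma-1)$ and $\chi_1\Gamma'$ are $O(\kappa)$. Since $|y-\bar\lambda\sigma|^2=(\lambda-\bar\lambda)^2+\lambda\bar\lambda|\hat y-\sigma|^2$, we have
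$$\int_{S^2}\ \sup_{|\bar\lambda-1|\lesssim\kappa}\Big|\frac1{|y-\bar\lambda\sigma|}-\frac1{|\hat y-\sigma|}\Big|\,d\sigma\lesssim\kappa .$$
Comparison with (4.2) gives $\hat y\cdot B[\chi\zeta]=\varepsilon N(\chi\eta)+O(\kappa^2)$.

*Far part.* On $\operatorname{supp}(1-\chi)$ we have $D\gtrsim h+\bar h$, and
$$N((1-\chi)\eta)(\mu)=\int_{S^2}\hat y\cdot k_0(\hat y,\sigma)(1-\chi)\eta\,d\sigma .$$
The region $\bar h\le\delta$ contributes $O(\varepsilon\delta^2/h^3)\equiv0$ to each side of (7.3). For $\bar h>\delta$, use $k_0(y,\bar\lambda\sigma)=\bar\lambda^{-1}k_0(y/\bar\lambda,\sigma)$ and the gradient bound in (2.1). The two sides then differ by at most
$$C\int_\delta^{\sqrt2}\bar\kappa(\kappa+\bar\kappa)\frac{\bar h^2}{(h+\bar h)^4}\,\bar h\,d\bar h\lesssim\frac{\varepsilon^2\ell}{h^4}\equiv0 .$$
This proves (7.3). ∎

The next lemma compares the nonlinear self-interaction of $\tilde\xi$ with $Q$, without using any regularity of $\tilde\xi$. It relies on the symmetrization of Delort and Schochet [14, 28].

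**Lemma 9.** $\displaystyle\frac1{2\pi}\int_{h>\delta}\tilde\xi\,\tilde v\cdot\nabla f\,dy=Q(q)+o(1)F.$

*Proof.* The left side equals $\frac1{2\pi}\iint_{h,\bar h>\delta}H\,\tilde\xi(y)\tilde\xi(\bar y)\,dy\,d\bar y$, where
$$H(y,\bar y)=\tfrac12\big(\nabla f(y)\cdot k_0(y,\bar y)+\nabla f(\bar y)\cdot k_0(\bar y,y)\big).$$
Let $E(\mu,\bar\mu)$ be the average of $|\hat y-\bar y/\bar\lambda|^{-1}$ over rotations of $\bar y$ about the axis. Then $E=\sum_jP_j(\mu)P_j(\bar\mu)$, which lies in $L^2([-1,1]^2)$. We claim that
$$|H|\lesssim h^2\bar h^2E(\mu,\bar\mu)\qquad\text{for }y,\bar y\in\mathcal L\text{ with }h,\bar h>\delta.\tag{7.4}$$

Where $h\gtrsim\delta$ and $|\lambda-1|\lesssim\varepsilon/h^2$, estimate (4.8) gives $|\nabla f|\lesssim h^4$ and $|\nabla^2f|\lesssim h^3$.

If $h\asymp\bar h$, then $|\nabla f(y)-\nabla f(\bar y)|\lesssim h^3|y-\bar y|$. Symmetrize the kernel in (3.2) before averaging over rotations. The result is bounded by
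$$C\,\frac{|\nabla f(y)-\nabla f(\bar y)|\,\bar\rho+|\nabla f(\bar y)|\,|y-\bar y|}{|y-\bar y|^2}\lesssim\frac{h^4}{|y-\bar y|},$$
which gives (7.4). If $\bar h\le h/2$, then (2.1) gives
$$|H|\lesssim\frac{h^4\bar h^2+\bar h^4h^2}{h^3}\lesssim h\bar h^2,$$
while $E\gtrsim1/h$. The case $h\le\bar h/2$ is symmetric. This proves (7.4).

Fix $\mu\ne\bar\mu$ in $(-1,1)$ and let $\varepsilon\to0$. The points of $\mathcal L$ with these coordinates tend to $S^2$, and $\nabla f\to h^4\hat y$. So $H$ tends to a limit $H_0(\mu,\bar\mu)$, uniformly in the radial variables.

The normal velocity of a smooth sheet is the principal value of its Biot–Savart integral. Symmetrizing that integral gives
$$Q(q)=2\pi\iint H_0\,q(\mu)q(\bar\mu)\,d\mu\,d\bar\mu$$
for polynomials $q$. By (7.4) and density, this holds whenever $\|q\|<\infty$.

By (7.4) and dominated convergence, the function
$$\mathbf 1_{h,\bar h>\delta}\ \frac{\sup_{\lambda,\bar\lambda}|H-H_0|}{h^2\bar h^2}$$
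tends to zero in $L^2(d\mu\,d\bar\mu)$, where the supremum is over points of $\mathcal L$. This function depends only on $\varepsilon$. By Cauchy–Schwarz, the error in the lemma is $o(1)\|\mathfrak m\|^2$, which is $o(1)F$ by (5.4). ∎

We can now estimate $F$. By (3.3) and (6.11), on $\mathcal L$,
$$V\cdot\nabla h^4=\big(-2(1-\mu)J+o(1)\big)h^4,\qquad \tilde v\cdot\nabla h^4=o(1)h^4 .$$
Combining this with (7.1), the terms involving $\mu J$ cancel:
$$\dot f=-(2J+o(1))f+\mathbf 1_{h>\delta}\big(\tilde v\cdot\nabla f+h^4(\tilde b-\tilde c\mu)\big)+h^4\mathcal R .$$
This cancellation is the reason for the weight $h^4$.

In $\lambda<2$ we have $\tilde\xi f=\xi f_++(1-\xi)f_-$. This function is Lipschitz, and since $\dot\xi=0$ its material derivative is $\tilde\xi\dot f$. Its flux through $\lambda=2$ is outward by (6.12), and $\operatorname{div}V=O(\varepsilon)$. Moreover
$$\int|\tilde\xi|h^4|\mathcal R|\,dy\lesssim\varepsilon^{5/3}\ell\,\|\mathfrak m\|\Big(\int_{-1}^1\frac{d\mu}{(h+\delta)^2}\Big)^{1/2}\lesssim\varepsilon^{5/3}\ell^{3/2}F^{1/2}.$$
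Lemma 9 and (5.2) therefore give, for almost every $\tau$ and some $c_0>0$,
$$F_\tau\le-2F_1-c_0(F-F_1)+Q(q)-\Lambda(\alpha_0^2+\alpha_1^2)+o(1)F+C\varepsilon^{5/3}\ell^{3/2}F^{1/2}.$$
By (4.3) and (5.4), $Q(q)-\Lambda(\alpha_0^2+\alpha_1^2)\le(1.9+o(1))F_1$. After decreasing $c_0$, we obtain
$$F_\tau\le-c_0F+C\varepsilon^{10/3}\ell^3 .$$
Since $\varepsilon_\tau/\varepsilon=o(1)$, $F(0)\lesssim\varepsilon_0^4$ and $\frac{10}3>\frac{13}4$, it follows that
$$F=o(1)\,\varepsilon^{13/4}.\tag{7.5}$$

## 8. Proof of Proposition 7

**(H4).** The bound for $F$ is (7.5). By (5.2) and (6.4), $|c-\frac23|\lesssim\varepsilon$.

**(H3).** Suppose a particle of $\operatorname{supp}\xi$ first reaches $|x|=2R$ at $\tau_*$. It has $r\le R+2a$, and hence $\rho\ge1/\varepsilon$. By (6.3), its physical speed is $O(\varepsilon^{2/9}R^ma^2)$. This is less than $2R_t$, a contradiction.

**(H2).** Consider a trajectory in $\operatorname{supp}\xi$ with $\lambda\ge2$ and $y_1\ge-L$ at $\tau_*$. By (6.12), it had $y_1>-L$ at all earlier times.

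Let $[\tau_1,\tau_*]$ be the maximal interval on which $\lambda\ge2$. By (H1), or by (5.1) if $\tau_1=0$, we have $y_1<0$ and $\rho\lesssim\varepsilon^{1/2}$ at $\tau_1$. The trajectory lies in $\mathcal T$ throughout this interval. By (6.12), $\tau_*-\tau_1\le2L(\tau_*)$, so by (6.1) the parameter $\varepsilon$ changes only by a factor $1+o(1)$.

On $\mathcal T$, the bounds (2.1), (6.4) and (6.6) give
$$|V_\rho|/\rho\lesssim|y_1|^{-4}+L^{-1}+(1+L+y_1)^{-4}.$$
By (6.12), the time integral of the right side along the trajectory is $O(1)$. Hence at $\tau_*$ we have $y_1<0$ and $\rho\lesssim\varepsilon^{1/2}=o(1/L)$.

**(H1).** We first need a pointwise bound for $\tilde v$. Write $\mu=\cos\theta$. For $y,\bar y\in\mathcal L$ we have $h\lesssim\bar h+D_+$, $\bar\rho\le D_+$ and $\bar\rho\lesssim\sin\bar\theta\lesssim\bar h$. These imply
$$h^{3/2}\bar\rho^3/D_+^2\lesssim\bar h^2\sin^{1/2}\bar\theta .$$
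Use (2.1) and split the integral at $D=l$. By Cauchy–Schwarz,
$$h^{3/2}|\tilde v(y)|\lesssim l+\int_0^\pi\frac{\bar h^2\sin^{1/2}\bar\theta\;\mathfrak m(\bar\mu)}{\max(l,|\theta-\bar\theta|)}\,d\bar\theta\lesssim l+l^{-1/2}\|\mathfrak m\| .$$
Take $l=\varepsilon^{13/12}$. Since $\|\mathfrak m\|\lesssim\varepsilon^{13/8}$, we get $|\tilde v|\lesssim\varepsilon^{13/12}h^{-3/2}$ on $\mathcal L$.

We have $|\nabla z|\lesssim1$ on $\mathcal L\cap\{h>\delta\}$, and $h\gtrsim\varepsilon^{1/2}$ on $\mathcal L$. So (7.1) yields
$$\dot z=-2\mu Jz+O(\varepsilon^{13/12}\ell\,h^{-3/2})=-2\mu Jz+o(1)\,\nu h^{-3/2}.$$
By (3.3) and (6.11), the material derivative of $\nu\beta$ is
$$-\nu J(1-\mu^2)\beta'+O(\nu\delta\ell h^{-2})=-\nu J(1-\mu^2)\beta'+o(1)\,\nu h^{-3/2}.$$
Therefore, on the surface $z=\pm\nu\beta$,
$$(\partial_\tau+V\cdot\nabla)(z\mp\nu\beta)=\pm\nu J\big((1-\mu^2)\beta\big)'+o(1)\nu h^{-3/2}=\mp\big(\tfrac14J+o(1)\big)\nu h^{-3/2}.\tag{8.1}$$

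The sets $\operatorname{supp}\xi$ and $\operatorname{supp}(1-\xi)$ are transported by $V$. Suppose a trajectory in one of them violates (H1) at $\tau_*$. If it has $\lambda=2$ at that time, then it lies in $\mathcal T$. For $\operatorname{supp}\xi$ this follows from (H2), and for $\operatorname{supp}(1-\xi)$ it follows from $z+\nu\beta\le0$.

By (6.12), the trajectory was therefore in $\lambda<2$ just before $\tau_*$ in every case. So it reaches $z=\nu\beta$ from below, or $z=-\nu\beta$ from above. Both contradict (8.1). ∎

## 9. Proof of Theorem (b)

Take any datum satisfying (5.1), with $\varepsilon_0$ small. By Proposition 7, the estimates above hold on the whole interval of existence.

On a bounded $\tau$-interval, (6.1) keeps $R$, $a$, $1/a$ and $t$ bounded, and (H3) keeps $\omega$ bounded. So the Euler solution and the parameters continue for all $\tau\ge0$.

By (6.1), $\varepsilon\asymp(\tau+1/\varepsilon_0)^{-1}\to0$. Hence $\log R=\int c\varepsilon\,d\tau\to\infty$, and $R^{3m}a^7$ converges to a limit $A_\infty^7>0$. As $\tau\to\infty$,
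$$a\sim A_\infty R^{-3m/7},\qquad \frac{dR}{dt}=cR^ma^2\sim\tfrac23A_\infty^2R^{m/7}.$$
Since $m>7$, the time $t$ tends to a finite limit $T$, and
$$R^{-(m-7)/7}\sim\tfrac{2(m-7)}{21}A_\infty^2\,(T-t).$$
With $m=d-3$, this is item 1. Item 2 follows from (6.10) and $\varepsilon\to0$.

By (6.3) and (6.10), $\|u\|_\infty\asymp R^ma^2$. Since $\xi=1$ on $\lambda\le\frac34$, we have $\|\omega\|_\infty\gtrsim R^ma$. This gives item 3, and shows that $T$ is the lifespan.

Finally, the fraction of the energy in $\{\lambda\le M\}$ is $\int_{\lambda\le M}W|v|^2\big/\int W|v|^2$. By (6.2) and (6.10), its lower limit as $t\uparrow T$ is at least
$$\frac{\int_{\lambda\le M}|v_*|^2}{\int|v_*|^2+o(1)} .$$
This exceeds $1-\vartheta$ when $M$ is large and $\varepsilon_0$ is small, which is item 4. ∎
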